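# Rigorous bounds on the critical exponents of the basic contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove explicit bounds on the critical exponents of the one-dimensional basic contact process. The gap of the master operator on the infinite lattice closes at least as fast as $(\lambda^*-\lambda)^{11/8}$, so that $\nu_\parallel\ge 11/8$. We also obtain $\nu_\perp\ge 13/17$ and $z\le 40/21$, and show that the supercritical edge speed is at most $2\sqrt{\lambda(\lambda-\lambda^*)/\lambda^*}$. The proofs combine a monotonicity property of conditioned infection paths with identities for the slowest mode. They use no scaling hypothesis and no numerical computation.

PACS numbers: 64.60.Ht, 05.70.Jk, 02.50.Ga

Keywords: contact process, directed percolation, spectral gap, correlation inequalities

---

Directed percolation (DP) is believed to describe the generic continuous transition into an absorbing state [1]. In one dimension its exponents have been estimated very accurately. By diagonalising the master operator of the contact process, de Mendonça [2] found $z=1.580\,77(2)$, $\nu_\perp=1.096\,81(2)$ and $\delta=0.162(2)$, and series expansions give further digits [3]. These figures rest on scaling assumptions and on extrapolation. Far less has been proved.

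In the basic contact process (CP) on $\mathbb Z$, an infected site recovers at rate $1$ and infects each neighbour at rate $\lambda$ [4]. The critical point satisfies $1.538<\lambda^*<1.942$ [5]. Durrett, Schonmann and Tanaka showed that the critical lifetime on $L$ sites lies between $L$ and $L^4$, and related work gives scaling and hyperscaling relations [6, 7]. The box-crossing theorem of Duminil-Copin, Tassion and Teixeira [8] amounts to $1<z\le5/2$. For oriented bond percolation, Spece [9] has recently obtained $z\le2-\varepsilon$ with an unspecified $\varepsilon>0$. If the various correlation lengths are identified, these results and the inequality $\nu_\parallel+\nu_\perp\ge2$, in the spirit of [10], give $\nu_\parallel>1$ and $\nu_\perp>2/3$. We know of no better explicit bounds in the literature.

In this work we study the quantity on which [2] is based, the gap, directly on the infinite lattice. Let $P(t)$ be the survival probability from one infected site and $\rho=\lim_{t\to\infty} P(t)$. For $\lambda<\lambda^*$, the gap $E$ and the correlation lengths are defined by
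$$P(t)=e^{-Et+o(t)},\qquad \xi_\parallel=1/E,\qquad \mathbb P(0\text{ ever infects }n)=e^{-n/\xi_\perp+o(n)} .$$
Both lengths are finite [4]. The last probability is supermultiplicative, and hence at most $e^{-n/\xi_\perp}$. Let $r_t$ be the right edge of the process started from $(-\infty,0]$, and let $\alpha=\lim r_t/t$ be its speed. Throughout, $c$ and $C$ denote positive absolute constants.

**Theorem.** *For $1\le\lambda<\lambda^*$,*
$$E\le C(\lambda^*-\lambda)^{11/8},\tag{1}$$
$$\xi_\parallel\le C(\xi_\perp\log 2\xi_\perp)^{40/21}.\tag{2}$$
*Moreover,*
$$\limsup_{\lambda\uparrow\lambda^*}\frac{\log\xi_\perp}{|\log(\lambda^*-\lambda)|}\ge\frac{13}{17},\tag{3}$$
*and for every $\lambda>\lambda^*$,*
$$\alpha\le2\sqrt{\lambda(\lambda-\lambda^*)/\lambda^*}.\tag{4}$$

We use the graphical representation, its invariance under time reversal (self-duality), and the van den Berg–Kesten (BK) inequality [4]. We write $A\to B$ if an infection path joins $A$ to $B$, and $\eta^A_t$ for the process started from $A$. Two paths that exchange their order must meet, so leftmost and rightmost connecting paths are well defined.

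We also need the following theorem of van den Berg, Häggström and Kahn (BHK) [11, Theorem 3]. Consider independent bond percolation on a directed graph, conditioned on $F\not\to D$. Then the indicators of the events "$e$ lies on an open path starting in $F$" and "$e$ lies on no open path ending in $D$", taken over all edges $e$, are positively associated.

Our first step is a monotonicity property. Fix $t$, and let $B_y=(-\infty,y]\times\{t\}$ with $y\le\infty$. For a site $x$ and a set $F\subset(x,\infty)$ at time zero, put
$$\Omega(x,y,F)=\{x\to B_y,\ F\not\to B_y\}.$$

**Lemma.** *Let $x'\le x$, $y'\le y$ and $F'\supset F$. On passing from the law conditioned on $\Omega(x,y,F)$ to the law conditioned on $\Omega(x',y',F')$, with the target changed accordingly:*

*(a) the probability that a given $G\subset(-\infty,x')$ fails to reach the target does not increase;*

*(b) the probability that a given $G\subset(x,\infty)$ fails to reach the target does not decrease;*

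*(c) if $x=x'=0$ and $s\le t$, the probability that the rightmost path from $0$ to the target avoids site $1$ during $[0,s]$ does not decrease.*

The proof adapts the Markov chain argument of [11]. Closely related statements without the set $F$ are due to Andjel and Gray [12].

*Proof.* Discretise time in layers of thickness $\epsilon$. Vertical edges are open with probability $1-\epsilon$. Diagonal edges point right in even layers and left in odd layers, and are open with probability $2\lambda\epsilon$. It suffices to treat this model with finite sets, then let $\epsilon\to0$ and take monotone limits in the sets. Paths are ordered pointwise. The minimum and the maximum of two paths are paths made of their edges.

Let $\Gamma^-$ and $\Gamma^+$ be the leftmost and rightmost open paths from $x$ to $B_y$. Conditionally on $\Omega$, each can be sampled from the other as follows.

(i) Given $\Gamma^+=\gamma$, the edges to the left of $\gamma$ are unconditioned. Thus $\Gamma^-$ is the leftmost path from $x$ to time $t$ in $\omega\cup\gamma$, where $\omega$ is a fresh configuration.

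(ii) Given $\Gamma^-=\gamma$, the edges to the right of $\gamma$ are conditioned only on $F\not\to D$, where $D$ consists of $B_y$ and the vertices weakly to the left of $\gamma$. Sample the set $\mathcal C$ of vertices reached from $F$ under this conditioning. Then $\Gamma^+$ is the rightmost path from $x$ to $B_y$ in $\omega\cup\gamma$ that avoids $\mathcal C$, again with $\omega$ fresh.

Alternating (i) and (ii) defines a Markov chain which converges to the conditional law of $(\Gamma^-,\mathcal C,\Gamma^+)$. Indeed, step (i) returns the leftmost path of the graph with probability bounded below. We couple the primed and unprimed chains using the same $\omega$, and check that each step preserves the order $\gamma'\le\gamma$.

In step (i), the minimum of $\gamma'$ and the unprimed output is open in $\omega\cup\gamma'$. The primed output therefore lies weakly to the left of the unprimed one.

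In step (ii) we have $D'\subset D$. The event $\{F\not\to D\}$ is decreasing in the cluster of $F$. By BHK, this cluster is thus stochastically larger given $F\not\to D'$ than given $F\not\to D$. The event $\{F'\setminus F\not\to D'\}$ is decreasing in the set of edges leading to $D'$, so by BHK imposing it enlarges the cluster further. We may therefore arrange $\mathcal C'\supset\mathcal C$. The maximum of $\gamma$ and the primed output is then open in $\omega\cup\gamma$, avoids $\mathcal C$, and ends in $B_y$. So the order is again preserved.

This proves (c). Given $\Gamma^+$, the probability in (a) increases as $\Gamma^+$ moves to the right. Given $\Gamma^-$ and $\mathcal C$, the probability in (b) is that of having no fresh path from $G$ to $D$ avoiding $\mathcal C$. It increases with $\mathcal C$ and decreases with $D$. ∎

The lemma will often be applied at records. Let $\Gamma$ be the rightmost path from some source to some target. We say that $\Gamma$ sets a *record* at $(k,s)$ if it jumps from $k-1$ to $k$ at time $s$, having been below $k$ until then. Consider an arrow from $k-1$ to $k$ at time $s$ whose tail is infected. Let $F$ be the set of sites reached at time $s$, this arrow included, by paths from the source that visited $[k,\infty)$ earlier. There is a record precisely when
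$$(k,s)\to\text{target},\qquad F\not\to\text{target}.\tag{5}$$
This requires $k\notin F$. In that case $F\subset(k,\infty)$, since a path returning from $[k,\infty)$ to the left of $k$ would meet the path that infects $k-1$. After the record, $\Gamma$ is the rightmost path from $(k,s)$.

We now take $1\le\lambda<\lambda^*$ and introduce the slowest mode. Sturm and Swart [13] proved the following facts.

- Up to a factor, there is a unique translation-invariant, locally finite measure $M$ on nonempty configurations which the dynamics multiplies by $e^{-Et}$. It is carried by finite sets.
- The law of $\eta^{\mathbb Z}_t$, multiplied by $e^{Et}$, converges to a positive multiple of $M$ on local events that require an infected site.
- The gap is continuously differentiable in the recovery rate, with the derivative given in Eq. (6) below.

Normalise by $M(\max X=0)=1$. Modulo translations, $M$ is then the quasi-stationary distribution, and we denote its averages by $\langle\cdot\rangle$. The function $h(X)=M(Y:Y\cap X\ne\emptyset)$ satisfies $\mathbb E\,h(\eta^X_t)=e^{-Et}h(X)$ by duality. Define
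$$N=\langle|X|\rangle,\qquad W=\langle\max X-\min X+1\rangle,\qquad S=\langle h\rangle,\qquad K=N^2/S .$$
The number $S$ is the mean number of relative shifts at which two independent quasi-stationary clusters meet. Hence $S\le N^2$ and $S\le2W$. With $\kappa=1/\lambda$, the derivative formula of [13] reads
$$\frac{d(E/\lambda)}{d\kappa}=I:=\frac1S\,(M\otimes M)(X\cap Y=\{0\}).\tag{6}$$
It is also known that $E\to0$ as $\lambda\uparrow\lambda^*$ [14].

Let $\pi=M(\,\cdot\,,\,0\in X)/N$. This is the limiting law of $\eta^{\mathbb Z}_t$ given that the origin is infected. By duality and part (a) of the lemma, for $G\subset(-\infty,0)$ and $F\subset(0,\infty)$,
$$\pi(X\cap G=\emptyset\mid X\cap F=\emptyset)\quad\text{is nonincreasing in }F.\tag{7}$$
The mirror statement holds as well. Comparison with $F=\emptyset$ gives Konno's inequality [11], which says that vacancies on opposite sides of an infected site are negatively correlated.

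We derive Eq. (1) from three inequalities between $I$, $N$, $S$ and $E$. For the first, write $I=K\,(\pi\otimes\pi)(X\cap Y=\{0\})$. Apply Konno's inequality to $X$ with $Y$ fixed. This replaces the two sides of $X$ by independent copies. Then apply it to $Y$ with these copies fixed. The result is
$$(\pi\otimes\pi)(X\cap Y=\{0\})\le(\pi\otimes\pi)(\max(X\cap Y)=0)\ (\pi\otimes\pi)(\min(X\cap Y)=0).$$
Each factor equals $S/N^2$, so
$$I\le1/K.\tag{8}$$

The second inequality needs a moment bound. Let $f(X)=m(Y:Y\cap X\ne\emptyset)$, where $m$ is any translation-invariant, locally finite measure. We claim that
$$\langle f^2\rangle\le2\langle f\rangle^2.\tag{9}$$
Write $f(X)=\sum_{x\in X}\psi(X-x)$ with $\psi(X)=m(\max(X\cap Y)=0)$. Ordering the two sites in the expansion of $f^2$ gives
$$\langle f^2\rangle\le2N\,\pi\big[\psi(X)\,f(X\cap(-\infty,0])\big].$$
Under $\pi$, the first factor is a positive combination of vacancy indicators on the right of the origin. The second is a positive combination of hitting indicators on the left. By (7), the conditional mean of the second factor given any such vacancy is at most its mean given $\max X=0$, which is $\langle f\rangle$. Since $N\pi[\psi]=\langle f\rangle$, the claim follows.

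Start the CP from the quasi-stationary distribution. Then $e^{Et}h(\eta_t)$ is a martingale with second moment $e^{Et}\langle h^2\rangle$. Its squared jumps therefore accumulate at the initial mean rate $E\langle h^2\rangle\le2ES^2$. A recovery at $x$ changes $h$ by $\Delta_x=h(X)-h(X\setminus\{x\})$. An infection just beyond either end of $X$ raises $h$ by at least $M(\min Y=0)=1$. Thus
$$2\lambda+\Big\langle\sum_{x\in X}\Delta_x^2\Big\rangle\le2ES^2 .$$
On the other hand, $\langle\sum_{x\in X}\Delta_x\rangle=SI$ by the definition of $I$. The Cauchy–Schwarz inequality, used as in [15], gives
$$I^2\le2NE,\qquad\text{and also}\qquad ES^2\ge1.\tag{10}$$

The third inequality is
$$ES^2\le CK.\tag{11}$$
To prove it we follow the rightmost path of a cluster conditioned on a long life. On a time interval $[a,b]$, place a source $X$ at time $a$ and a target $Y$ at time $b$ according to $M\otimes M$, modulo joint translations. Give weight $e^{E(b-a)}/S$ to the event $X\to Y$. This defines a probability measure $Q$. It keeps its form on subintervals when $X$ and $Y$ are replaced by their descendants and ancestors. The rightmost connecting path $\Gamma$ therefore has stationary increments and is invariant under time reversal.

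Let $p(s)$ be the rate at which $\Gamma$ sets records relative to the preceding $s$ units of time. Let $q(s)$ be the probability that the rightmost path from the origin to $Y$ avoids site $1$, where $Y$ is placed at time $s$ according to $M$ and we condition on $0\to Y$. This conditioning event has weight $Ne^{-Es}$.

By (5) and part (c) of the lemma, with $y=\infty$ and $t\to\infty$, a record stands for a further time $s$ with probability at least $q(s)$. Two records with this property are more than $s$ apart. Hence $p(s)q(s)\le1/s$.

Next, a record at the origin at time zero requires three independent things:

- an arrow from $-1$ to $0$, of rate $\lambda$;
- a connection from $0$ to the target at time $s$, of weight $Ne^{-Es}$;
- a connection to $-1$ from the source at time $-s$, with no connecting path visiting $0$. By time reversal this has weight $q(s)Ne^{-Es}$.

So $p(s)\le\lambda Kq(s)$, and consequently $p(s)^2\le\lambda K/s$. The mean of $\max_{0\le u\le s}(\Gamma_u-\Gamma_0)$ is $\int_0^sp(u)\,du$, and the increments of $\Gamma$ are symmetric. Therefore
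$$\mathbb E_Q|\Gamma_s-\Gamma_{-s}|\le4\sqrt{2\lambda Ks}.\tag{12}$$

For a lower bound, apply the BK inequality and then (9) to $f(X)=\mathbb P(\eta^X_s\ne\emptyset)$, which has the required form by duality. This yields
$$\big\langle\mathbb P(\text{two disjoint paths from }X\text{ last until time }s)\big\rangle\le2e^{-2Es}.\tag{13}$$
By Cauchy–Schwarz and $\langle h^2\rangle\le2S^2$, the $Q$-probability of two such paths from the source during $[-s,0]$ is at most $2e^{-Es/2}$. The same holds for paths to the target during $[0,s]$. Take $s=5/E$, so that neither event occurs with probability at least $1/2$.

When neither occurs, the rightmost paths from the source to the infected sites at time zero meet pairwise, and so they share their starting point. Thus $\Gamma_{-s}$ is determined by the past half alone, and likewise $\Gamma_s$ by the future half. Under $Q$ the two halves are sampled as independent surviving clusters, and each relative shift at which they meet has weight $1/S$. On this event, each value of $\Gamma_s-\Gamma_{-s}$ therefore has probability at most $1/S$.

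If $S\ge8$, it follows that $|\Gamma_s-\Gamma_{-s}|\ge S/8$ with probability at least $1/8$, and (12) gives (11). If $S<8$, then (11) holds because $E\le1\le K$.

We can now prove Eq. (1). By (10) and (8),
$$I^4\le4KSE^2\le4SE^2/I .$$
By (11) and (8), $S^2\le C/(IE)$. Hence $I^{10}\le16S^2E^4\le CE^3/I$, that is,
$$I\le CE^{3/11}.$$
In view of (6), the function $(E/\lambda)^{8/11}$ has a bounded derivative in $\kappa$. It vanishes at the critical point, which proves (1).

We turn to the spatial length. Let $L$ be the least integer exceeding both $W$ and $\xi_\perp$. We first show that $L$ is finite and
$$L\le C\xi_\perp\log2\xi_\perp.\tag{14}$$
Run the quasi-stationary process for a time $s$, and suppose that its final width is at least $n>3$. Either the event in (13) occurs, or the paths to the two extreme sites meet. In the latter case, some arrow with an infected tail is followed by a displacement of at least $(n-3)/2$. The expected number of arrows with infected tails is at most $2\lambda N/E$. Thus
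$$e^{-Es}\,\mathrm{Prob}(\text{width}\ge n)\le2e^{-2Es}+(4\lambda N/E)\,e^{-(n-3)/(2\xi_\perp)} .$$
Choose $Es=(n-3)/(4\xi_\perp)$ and sum over $n$. Since $\xi_\perp\ge1/\log2$, we get $W\le C\xi_\perp\log(2N/E)$. Now $N\le L$, and $1/E\le S^2\le4L^2$ by (10). Equation (14) follows.

The remaining ingredient of (2) and (3) is
$$N\le C(EL^2)^5.\tag{15}$$
Introduce the vacancy probabilities
$$w(k,l)=\pi(X\cap[-l,k]=\{0\}),\qquad U_n=w(n,0),\qquad e_l=Nw(\infty,l).$$
Here $e_l$ is the probability that the $l$ sites behind the right edge are healthy. In particular $e_l\ge\mathrm{Prob}(|X|=1)=E$. Counting the infected sites that are followed by $n$ healthy ones gives
$$1/N\le U_n\le(1+W/n)/N .$$
We also have $e_1,U_6\ge c$, as one sees by prescribing the nearby arrows and recoveries during one unit of time.

Put $\varphi_n=\log(U_{n-1}/U_n)$. Then
$$w(k,l)\ge U_ke_l,\qquad \varphi_l\le\log(e_{l-1}/e_l),\qquad \varphi_{n+1}\le\varphi_n.\tag{16}$$
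The first two statements follow from (7) and its mirror image. The third follows from part (b) of the lemma with $x=-n$, $F=[1-n,0]$ and $G=\{1\}$.

Next we use the evolution equation for an interval, familiar from the work of Holley and Liggett [16]. Applied to $M(X\cap[1,n]\ne\emptyset)$, which is at most $W+n$, it gives
$$\sum_{k+l=n-1}w(k,l)=2\lambda U_n+\frac EN\,M(X\cap[1,n]\ne\emptyset)\le\big(2\lambda+E(W+n)\big)U_n .$$
Take $n=2m$ and use the symmetry of $w$. By (16), $w(2m-1-l,l)\ge U_{2m}\,e_l\,(1+(l+1)\varphi_{2m})$. With $\bar e_l=e_l-E\ge0$, we obtain
$$\sum_{l<m}\bar e_l+\varphi_{2m}\sum_{l<m}(l+1)e_l\le\lambda+EW/2.\tag{17}$$

A complementary bound comes from the half-line process. Let $e_l(t)$ be the supremum over $y$ of the probability that the $l$ sites behind $r_t$ are healthy, given $r_t=y$. By duality and part (a), $\limsup_{t}e_l(t)\le w(k,l)/U_k$ for every $k$. Hence $\limsup_te_l(t)\le e_l$. For $\theta=1/L$, the jump rates of the edge give
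$$\frac d{dt}\log\mathbb E\,e^{\theta r_t}\ge(e^\theta-1)\Big(\lambda-\sum_{l\ge0}e_l(t)e^{-\theta(l+1)}\Big).$$
But $\mathbb E\,e^{\theta r_t}$ is bounded in $t$, because $\mathbb P(r_t\ge n)\le\sum_{j\ge n}e^{-j/\xi_\perp}$ for $n\geq 1$ and $\theta<1/\xi_\perp$. Therefore
$$\lambda\le\sum_{l\ge0}e_le^{-(l+1)/L}\le\sum_{l\ge0}\bar e_le^{-(l+1)/L}+EL.\tag{18}$$

Letting $m\to\infty$ in (17) and comparing with (18), we find
$$\sum_{l\ge0}\bar e_l\min(l+1,L)\le4EL^2.\tag{19}$$
Inserting (18) and (19) back into (17) yields, for every $m\ge1$,
$$\varphi_{2m}\sum_{l<m}(l+1)e_l\le6EL+\sum_{m\le l<L}e_l.\tag{20}$$

It remains to integrate these inequalities over scales. Let $e(x)$ interpolate $e_l$ log-linearly, and put $g(x)=\varphi_{\lceil2x+4\rceil}$. Define $V$ on $[0,L]$ by
$$V(0)=0,\qquad V'(x)=6EL+\int_x^Le(y)\,dy .$$
Then $V-xV'=\int_0^xy\,e(y)\,dy$. In particular $V(1)\ge c$, and (19) gives $V(L)\le11EL^2$. Equation (20) with $m=\lceil x\rceil+1$, together with (16), shows that almost everywhere
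$$g\le\frac{V'}{V-xV'},\qquad g\le-\frac{e'}e .$$

Where $xV'\le\frac35V$, the first bound gives $g\le\frac52V'/V$. Consider then a component $(a,b)$ of the set $\{x\in(1,L):xV'>\frac35V\}$. On it,
$$\log\frac{V(b)}{V(a)}\ge\frac35\log\frac ba .$$
The function $xV'-\frac35V$ vanishes at interior endpoints, and its derivative is $\frac25V'-xe$. Hence $a^2e(a)\le\frac6{25}V(a)$ if $a>1$, and $b^2e(b)\ge\frac6{25}V(b)$ if $b<L$. The second bound on $g$ then gives
$$\int_a^bg\,dx\le\log\frac{e(a)}{e(b)}\le2\log\frac ba-\log\frac{V(b)}{V(a)}\le\frac73\log\frac{V(b)}{V(a)} .$$
The cases $a=1$ and $b=L$ cost only an additive constant, since $e(1)\le CV(1)$ and $L^2e(L)\ge V(L)/11$. Summing all contributions,
$$\log\frac{U_6}{U_{2L+4}}=2\int_1^Lg\,dx\le5\log V(L)+C .$$
As $U_{2L+4}\le2/N$, this proves (15).

Since $N^2\ge S\ge E^{-1/2}$, Eq. (15) gives $E^{-21/4}\le CL^{10}$. With (14), this is (2).

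For (3), write (15) as $1/E\le CL^2N^{-1/5}$. Equations (8) and (10) become
$$I/E\le CL^3N^{-11/5},\qquad I/E\le CLN^{2/5}.$$
Their geometric mean with weights $2/13$ and $11/13$ is $I/E\le CL^{17/13}$. If (3) failed, then by (14) the ratio $I/E$ would be integrable up to the critical point. By (6), $\log E$ would stay bounded, contradicting $E\to0$.

Finally, let $\lambda>\lambda^*$. We recall that $r_t/t\to\alpha>0$ almost surely, that $\alpha=\inf_t\mathbb E\,r_t/t$, and that $\alpha\to0$ as $\lambda\downarrow\lambda^*$ [17]. With $v=\alpha/\lambda$, we prove the following counterparts of (8) and (11):
$$v(\kappa_1)-v(\kappa_2)\le\int_{\kappa_1}^{\kappa_2}\frac{d\kappa}{\rho^2}\quad(\kappa_1<\kappa_2<1/\lambda^*),\qquad v\le2\rho^2.\tag{21}$$
Together they imply that $v$ is locally Lipschitz and that $-d(v^2)/d\kappa\le4$. Integration from the critical point gives $v^2\le4(1/\lambda^*-1/\lambda)$, which is (4).

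For the first inequality, rescale time so that the infection rate is $1$ and the recovery rate is $\kappa$. Let $X^a$ be the set of sites reached at time $s$ from $(-\infty,a]$. Let $Y^b$ be the set of sites at time $s$ that reach $[b,\infty)$ at time $t$. Russo's formula and translation invariance give
$$-\frac{\partial}{\partial\kappa}\mathbb E\,r_t=\int_0^t\sum_{a,b}\mathbb P(X^a\cap Y^b=\{0\})\,ds .$$
Let $X$ and $Y$ be independent versions of these sets with the half-lines replaced by $\mathbb Z$. By part (a), for $F\subset(0,\infty)$ and $G\subset(-\infty,0)$,
$$\mathbb P\big(0\in X^a,\ X^a\cap(F\cup G)=\emptyset\big)\le\mathbb P(0\in X^a,\ X^a\cap F=\emptyset)\,\frac{\mathbb P(0\in X,\ X\cap G=\emptyset)}{P(s)} .$$
Apply this with $Y^b$ fixed. Then apply its mirror image to $Y^b$, with $X^a$ and $X$ fixed. We obtain
$$\mathbb P(X^a\cap Y^b=\{0\})\le\frac{\mathbb P(\max(X^a\cap Y)=0)\ \mathbb P(\min(X\cap Y^b)=0)}{P(s)P(t-s)} .$$
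By translation invariance, the two factors in the numerator sum to at most one over $a$ and $b$ respectively. Thus $-\partial_\kappa\mathbb E\,r_t\le t/\rho^2$, and the first inequality follows.

For the second inequality we return to the original time scale. Let $\ell(u)$ be the expected number of $y\le0$ such that $0\to(-\infty,y]\times\{u\}$ and no such path visits site $1$. For $y\le0$, the rightmost path from $[1,\infty)$ to $B_y$, when it exists, has a last jump from $1$ to $0$. Decomposing at that jump and summing over $y$ gives, by reflection,
$$\alpha t\le\mathbb E\max(r_t,0)\le\lambda\int_0^tP(t-u)\,\ell(u)\,du .$$
In terms of the Laplace transform $\hat\ell$, this implies
$$\alpha\le\lambda\rho\,\liminf_{\epsilon\downarrow0}\epsilon\hat\ell(\epsilon).\tag{22}$$

To bound $\ell$, take the source $(-\infty,0]$. Let $R(s,u)$ be the mean rate of records at time $s$, summed over sites $k\ge1$, when the target is $\mathbb Z\times\{s+u\}$. Put $t=s+u$. By parts (c) and (b), for $F\subset(0,\infty)$,
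$$\sum_{y\le0}\mathbb P\big(\Omega(0,y,F),\text{ no path from }0\text{ to }B_y\text{ visits }1\big)\ge\mathbb P\big(\Omega(0,\infty,F)\big)\frac{\ell(u)}{P(u)} .$$

Now count the integers $y$ for which the rightmost path from the source to $B_y$ has maximum at least $\max(1,y)$. The values $y\ge1$ contribute at most $\mathbb E\sup_{s\le t}r_s$ to the mean count. By time reversal, so do the values $y\le0$. Decomposing each path at its last record and using (5), we get
$$\int_0^tR(t-u,u)\frac{\ell(u)}{P(u)}\,du\le2\,\mathbb E\sup_{s\le t}r_s=(2\alpha+o(1))\,t.\tag{23}$$

Furthermore, $\int_0^TR(s,u)\,ds\ge(\alpha-o(1))T$ uniformly in $u$. To see this, note that the first arrow from an infected $k-1$ to $k$ whose descendants survive for a time $u$ satisfies (5). Such an arrow occurs before time $T$ for every $k\geq1$ that an infinite path from the source has reached by then. To the left of $r_T$, the process agrees with $\eta^{\mathbb Z}_T$, which dominates the upper invariant measure. The starting points of infinite paths at time $T$ form an independent sample of that measure, which is mixing [4]. So, with probability tending to one, some infinite path has reached $(\alpha-o(1))T$.

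Taking Laplace transforms in (23) and using $P(u)\to\rho$ now gives $\limsup_{\epsilon\downarrow0}\epsilon\hat\ell(\epsilon)\le2\rho$. With (22), this yields $\alpha\le2\lambda\rho^2$. The proof of (21), and of the theorem, is complete.

Table 1 expresses the theorem in terms of exponents, with $\alpha\sim(\lambda-\lambda^*)^\sigma$. The inequalities (1)–(4) do not assume that these exponents exist. The bounds are much less precise than the numerical estimates, and they do not narrow the known interval for $\lambda^*$. For $\nu_\parallel$, they cover about half of the distance from the mean-field value $1$ to the numerical one.

**Table 1.** Bounds on the exponents of the one-dimensional CP. The earlier bounds are drawn from [8–10], partly for oriented percolation and with the different correlation lengths identified. The last column is from [3], using $\sigma=\nu_\parallel-\nu_\perp$.

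| Exponent | Earlier bound | This work | Series estimate |
|---|---|---|---|
| $\nu_\parallel$ | $>1$ | $\ge11/8=1.375$ | $1.733\,847(6)$ |
| $\nu_\perp$ | $>2/3$ | $\ge13/17=0.764\ldots$ | $1.096\,854(4)$ |
| $z$ | $<2$ | $\le40/21=1.904\ldots$ | $1.580\,745(10)$ |
| $\sigma$ | no explicit positive lower bound | $\ge1/2$ | $0.636\,99$ |

We add a remark on $\delta$. It was asked in [2] how this exponent is related to the spectrum of the master operator. If one assumes the usual forms $\alpha\sim(\lambda-\lambda^*)^{\nu_\parallel-\nu_\perp}$ and $\rho\sim(\lambda-\lambda^*)^{\delta\nu_\parallel}$, the first inequality in (21) gives
$$\delta\ge\frac{1+\nu_\perp-\nu_\parallel}{2\nu_\parallel}.$$
The right-hand side involves only exponents that are read off from the gap. The values in [2] give $\delta\ge0.104$. Unlike the theorem, this consequence depends on scaling.

To conclude, we have obtained explicit bounds on $\nu_\parallel$, $\nu_\perp$, $z$ and the edge speed of the basic CP by estimating the probability that a forward and a backward cluster meet in exactly one site. Under scaling, Eq. (11) amounts to $2-z\le1-2\delta z$, or numerically $0.42\le0.50$, so it is nearly sharp. Most of the loss occurs in (8), (10) and (15). An estimate of the form $I\le CSE$, which is consistent with the numerical exponents, would give $\nu_\perp\ge1$. We have not been able to prove it.
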